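\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[textwidth=15.5cm,textheight=23cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\JJ}{\mathbb J}
\newcommand{\G}{\mathcal G}
\newcommand{\E}{\mathcal E}
\newcommand{\Y}{\mathcal Y}
\newcommand{\HH}{\mathcal H}
\newcommand{\CC}{\mathcal C}
\newcommand{\w}{\mathfrak w}
\newcommand{\e}{\epsilon}
\newcommand{\wJ}{\widetilde J}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\jy}{\langle y\rangle}

\begin{document}

\title[The three-dimensional Brezis--Nirenberg problem]{Infinitely many solutions for the Brezis--Nirenberg problem on every three-dimensional domain}
\author{Claude}
\date{Autonomous unpublished manuscript}
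\subjclass[2020]{35B33; 35B44; 35J20; 35J61}
\keywords{critical problem, critical dimension, sign-changing solutions, crown solution}

\begin{abstract}
We prove that the Dirichlet problem for $-\Delta u-\lambda u=u^5$ has infinitely many solutions on every smooth bounded domain $\Omega\subset\R^3$ and for every $\lambda>0$. No symmetry, convexity or genericity is assumed, and $\lambda$ may be an eigenvalue. This solves the generalized Brezis open problem of Sun, Wei and Yang, who treated the ball. The main new ingredient is a closed zigzag of many bubbles of alternating sign, placed along a circle in the nodal set of a crown solution. It creates critical points with small nonzero critical value, and this value replaces the small parameter that the equation lacks.
\end{abstract}

\maketitle

\section{Introduction}
This paper concerns the Brezis--Nirenberg problem
\begin{equation}\label{BN}
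\left\{\begin{array}{ll}-\Delta u-\lambda u=u^5&\hbox{in }\Omega\\ u=0&\hbox{on }\partial\Omega\end{array}\right.
\end{equation}
on a smooth bounded domain $\Omega\subset\R^3$. Its solutions are the critical points of
$$J(u)=\frac12\int_\Omega(|\nabla u|^2-\lambda u^2)-\frac16\int_\Omega u^6,\qquad u\in H_0^1(\Omega).$$
Let $\sigma=\{\lambda_1,\lambda_2,\dots\}$ be the Dirichlet spectrum. For $\lambda\notin\sigma$ let $G_\lambda$ be the Green function of $-\Delta-\lambda$, and set
$$H_\lambda(x,x')=|x-x'|^{-1}-4\pi G_\lambda(x,x'),\qquad \phi(x)=H_\lambda(x,x).$$
The Robin function $\phi$ is real analytic and tends to $+\infty$ at $\partial\Omega$.

\medskip\noindent Problem \eqref{BN} is the case $N=3$, $\gamma=0$ of the equation $-\Delta u-\gamma|x|^{-2}u-\lambda u=|u|^{4/(N-2)}u$. For small $\lambda$, Esposito, Ghoussoub, Pistoia and Vaira \cite{EGPV} built one bubble when $\gamma\le\frac{(N-2)^2}4-1$, and towers of bubbles when $\gamma<\frac{(N-2)^2}4-4$. They also showed that both thresholds are sharp for radial solutions. Our problem lies beyond both, in the range where even one nontrivial solution is hard to find. For $\gamma=0$ the main known results are the following:
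\begin{itemize}
\item if $N\ge4$ there is a nontrivial solution for all $\lambda>0$ \cite{BN,CFP,HLWW}, and if $N\ge7$ there are infinitely many \cite{DS};
\item if $N=3$ and $\min\phi<0$ there is a least energy solution \cite{BN,CP,Dr}; for $\lambda<\lambda_1$ this condition reads $\lambda>\lambda_*$, where $\lambda_*=\lambda_*(\Omega)>0$;
\item if $N=3$ and $\Omega$ is a ball there are infinitely many solutions for all $\lambda>0$ \cite{SWY}, which answers Open Problem 1.1 of Brezis \cite{Br}; other symmetric domains are treated in \cite{SWY2} for small $\lambda$.
\end{itemize}
The proof in \cite{SWY} reflects a solution across the faces of a thin sector of the ball. Its authors ask, as the \emph{generalized Brezis open problem}, whether the conclusion holds on every strictly star-shaped domain of $\R^3$. We show that it holds on every domain.

\begin{theorem}\label{main}
Let $\Omega\subset\R^3$ be a smooth bounded domain and $\lambda>0$. Then \eqref{BN} has infinitely many solutions. More precisely, it has sign-changing solutions with arbitrarily large energy in each of the following cases:
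\begin{itemize}
\item[(I)] $\lambda\notin\sigma$ and $\min\phi\ge0$;
\item[(II)] $\lambda\notin\sigma$, $\min\phi<0$, and some least energy solution is an isolated solution;
\item[(III)] $\lambda\in\sigma$.
\end{itemize}
\end{theorem}
\noindent In the only remaining case there is a non-isolated solution, so the first assertion follows from the second. Case (I) contains the interval $0<\lambda\le\lambda_*$ of Brezis' question. Together with the Pohozaev identity we obtain:

\begin{corollary}
On a strictly star-shaped smooth bounded domain of $\R^3$, problem \eqref{BN} has no nontrivial solution if $\lambda\le0$, and infinitely many if $\lambda>0$.
\end{corollary}

\noindent The idea is as follows. Invert an entire solution $V$ of $-\Delta V=V^5$ at a point $P$, and concentrate it at $\bar x\in\Omega$ with scale $\mu$. If $V(P)$ is small, the energy changes by about
$$2\pi\phi(\bar x)V(P)^2\mu-\tfrac\lambda2m_0\mu^2,\qquad m_0>0.$$
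For fixed $\lambda$ and $\phi>0$, this expression has a critical point with small $\mu$ as soon as $P$ is a critical point of $V$ with \emph{small nonzero} critical value. We create such points by adding to a fixed sign-changing solution a zigzag of $2n$ bubbles of alternating sign, which straddles a circle in its nodal set. In cases (II) and (III), a solution or approximate solution on $\Omega$ takes the place of one bubble of the zigzag. The construction is local, which is why the shape of $\Omega$ does not matter.

\medskip\noindent Several ideas are borrowed. The fixed solution is the crown of del Pino, Musso, Pacard and Pistoia \cite{DMPP}, and we rely on its nondegeneracy, due to Musso and Wei \cite{MW}. Inverting a crown at its nodal set comes from \cite{SWY}. The number of bubbles serves as a parameter as in \cite{WY}, and it is chosen to avoid a resonance in the spirit of \cite{MM}. Two staggered polygons of bubbles of the same sign, around a positive bubble, appear in \cite{LS}.

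\medskip\noindent Section \ref{s2} studies the zigzag as a system of point charges. Sections \ref{s3} and \ref{s4} set up the reduction and prove Theorem \ref{main}. The technical proofs are in the Appendix, Section \ref{s5}.

\section{A zigzag on the nodal set of the crown}\label{s2}
We write $A\lesssim B$ if $A\le CB$ with $C$ independent of $n$, and $A\lessapprox B$ if this holds up to a power of $\log n$. We set $\jy=1+|y|$ and $\G f=\frac1{4\pi|\cdot|}*f$. The bubble with charge $q\neq0$ and center $y'$ is
$$U_{q,y'}(y)=q\,(q^4/3+|y-y'|^2)^{-1/2};\qquad -\Delta U_{q,y'}=U_{q,y'}^5,\qquad\int U_{q,y'}^5=4\pi q,$$
and $U=3^{1/4}(1+|y|^2)^{-1/2}$. A conformal Killing field $X$ acts by $Xu=X\cdot\nabla u+\frac16(\dv X)u$. For any ball $B$, symmetrization and the divergence theorem give
\begin{equation}\label{poh}
\int_Bg\,X\G(1_Bg)=0,\qquad\int_Bu^5Xu=\frac16\int_{\partial B}u^6X\cdot\nu .
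\end{equation}
By Poisson summation, the potential of a row of negative unit charges is
\begin{equation}\label{S}
\begin{aligned}
S(r,z)&=\lim_{L\to\infty}\Big[\sum_{j\in\Z,\,0<|j|<L}\frac1{|j|}-\sum_{j\in\Z+\frac12,\,|j|<L}\frac1{\sqrt{r^2+(z-j)^2}}\Big]\\
&=2\log\frac r2+2\gamma_E-4\sum_{k\ge1}(-1)^kK_0(2\pi kr)\cos(2\pi kz).
\end{aligned}
\end{equation}
Here $\gamma_E$ is Euler's constant and $K_0$ is the modified Bessel function. We put $S(r)=S(r,0)$. The inequalities $K_0\le K_{1/2}$ and $K_1\le K_{3/2}$ give
\begin{equation}\label{K}
K_0(t)\le0.521e^{-t},\qquad K_1(t)\le K_0''(t)\le0.63e^{-t}\qquad\hbox{for }t\ge5.8.
\end{equation}

\subsection{The crown}
We use the following known result. Part (a) is from \cite{DMPP} and part (b) from \cite{MW}; both are recalled in this three-dimensional form in \cite[Sections 1.2 and 2]{SWY}.\footnote{We refer to the journal version of \cite{MW}. Its preprint version is written for $N\ge4$.}

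\begin{theorem}\label{crown}
For large $m$ there is a solution $Q_m\in D^{1,2}(\R^3)$ of $-\Delta Q=Q^5$ such that:
\begin{itemize}
\item[(a)] $Q_m$ is even in $y_2$ and $y_3$, and invariant under the Kelvin transform and under the rotation by $2\pi/m$ about the third axis. Moreover $Q_m=U-\sum_{j=1}^mU_{q,\xi_j}+\varphi$, where $q\asymp(m\log m)^{-1}$, the $\xi_j$ form a regular polygon of radius $\sqrt{1-q^4/3}$ in $\{y_3=0\}$, and $|\varphi|\le C/\log m+C\sum_j(1+q^{-2}|y-\xi_j|)^{-1}$.
\item[(b)] The kernel of $\Delta+5Q_m^4$ in $D^{1,2}$ is spanned by the functions $XQ_m$, where $X$ generates a translation, a rotation, the dilation, or a special conformal map in the direction $e_1$ or $e_2$.
\end{itemize}
\end{theorem}

\noindent Let $(r,\vartheta,z)$ be cylindrical coordinates, $s=\log r$ and $\CC=\{r=1,\,z=0\}$.

\begin{lemma}\label{base}
For large $m$, a M\"obius transform $Q$ of $Q_m$ is independent of $\vartheta$ and even in $z$, and $v(s,z)=\sqrt r\,Q$ satisfies
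\begin{equation}\label{jac}
v=0,\qquad v_s>0,\qquad v_sv_{szz}>v_{ss}v_{zz}\qquad\hbox{on }\CC.
\end{equation}
\end{lemma}
\begin{proof}
Let $X$ generate the M\"obius maps that fix the unit circle pointwise. Then $XQ_m$ is odd in $y_3$ and invariant under the rotation by $2\pi/m$. By (b) it is a multiple of $\partial_3Q_m$. It is also odd under the Kelvin transform, whereas $\partial_3Q_m$ tends away from the circle to the Kelvin invariant function $\partial_3U$. Hence $XQ_m=0$.

Dilate by $m/2\pi$ about a point of the unit circle midway between two bubbles, and divide $Q_m$ by $mq/2\pi$. By (a) and Liouville's theorem the result is $c_m+S+o(1)$, smoothly away from the poles of $S$, with constants $c_m=O(\log m)$. The dilation Pohozaev identity on a small sphere around a pole gives $c_m(1+o(1))=o(1)$, so the limit is $S$. Inversion at the opposite point of the circle turns $Q_m$ into an axisymmetric function, even in $z$, with the same limit.

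The function $S(r)$ is increasing and vanishes at some $r_0>1$. For $r\ge1$, \eqref{S} expresses $r(rS')'$, $-S_{zz}(r,0)$ and $\partial_r(\sqrt rS_{zz})(r,0)$ as alternating series with decreasing terms and positive first term. Thus $v=\sqrt rS$ satisfies $v_s,v_{ss},v_{szz}>0>v_{zz}$ at $(r_0,0)$. These inequalities persist for large $m$ at a nearby zero, which we dilate to $r=1$.
\end{proof}
\noindent We fix $Q$ from now on, and put $m_0=\int Q^2|y-e_1|^{-4}dy\in(0,\infty)$.

\subsection{The interaction energy}
By \eqref{S} and \eqref{K}, $2S(r)-rS'(r)$ differs from $4\log\frac r2+4\gamma_E-2$ by less than $10^{-3}$ for $r\ge1.85$. So we can fix $D\in(1.85,1.86)$ with $2S(D)=DS'(D)$. Set
$$h=D/2,\qquad\beta=S'(D),\qquad\kappa=v_s/\beta,$$
where derivatives of $v$ are taken on $\CC$. For large $n$ let $\ell=2\pi/n$, $\JJ=\frac12\Z/n\Z$ and $\e_j=(-1)^{2j}$; we represent $j\in\JJ$ with $|j|\le n/2$. Four real sequences $\xi=(a,b,c,d)$ on $\JJ$ define points $y_j$ and charges $q_j$ by
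$$\vartheta_j=\ell(j+b_j),\quad z_j=\ell c_j,\quad s_j=\e_j\ell(h+d_j),\quad q_j=-\e_j\kappa\ell^2\sqrt{r_j}\,(1+a_j).$$
Their normalized energy is
\begin{equation}\label{F}
\begin{aligned}
F(\xi)&=\frac1{\kappa^2\ell^3}\Big[\frac12\sum_{i\ne j}\frac{q_iq_j}{|y_i-y_j|}+\sum_jq_jQ(y_j)\Big]\\
&=\frac12\sum_{i\ne j}\e_i\e_j\frac{(1+a_i)(1+a_j)}{\Delta_{ij}}-\frac1{\kappa\ell}\sum_j\e_j(1+a_j)v(s_j,z_j),
\end{aligned}
\end{equation}
where $\Delta_{ij}^2=\frac4{\ell^2}\sin^2\frac{\vartheta_i-\vartheta_j}2+\frac4{\ell^2}\sinh^2\frac{s_i-s_j}2+\frac{(c_i-c_j)^2}{r_ir_j}$.

We use the unitary Fourier transform on $\JJ$, with characters $e^{ij\theta}$, $\theta\in\ell\Z\cap(-2\pi,2\pi]$. Multiplication by $\e_j$ shifts $\theta$ by $2\pi$. There is one resonant frequency $\theta_*\in(2\pi-1,2\pi)$, see Lemma \ref{flat}. We only use those $n$ for which $\operatorname{dist}(\theta_*,\ell\Z)\ge\ell/4$; they form an infinite set with bounded gaps. On $\Xi=\{\xi:\sum b_j=0\}$ define
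$$\|\xi\|^2=\sum_\theta\Big[\Lambda|\hat a|^2+\theta^2|\hat b|^2+(\theta^2+\ell^2)\big||\theta|-\theta_*\big||\hat c|^2+\Lambda^{-1}|\hat d|^2\Big],\qquad\Lambda=\log\frac{20}{2\pi-|\theta|+\ell}.$$
Write $\partial c_j=c_{j+1/2}-c_j$, and $|\cdot|_p$ for the norms of sequences. The Cauchy--Schwarz inequality gives
\begin{equation}\label{norms}
\begin{gathered}
|a|_2+|\partial b|_2\lesssim\|\xi\|,\qquad|d|_2+|\partial c|_\infty\lessapprox\|\xi\|,\\
|b|_\infty+|c|_\infty+|\partial c|_2\lesssim\ell^{-1/2}\|\xi\|,\qquad|b|_2+|c|_2\lesssim\ell^{-1}\|\xi\|.
\end{gathered}
\end{equation}

\begin{proposition}\label{ladder}
There are a symmetric bilinear form $M$ on $\Xi$, an orthogonal splitting $\Xi=\Xi^+\oplus\Xi^-$ and $c_0>0$ independent of $n$, such that $\pm M(\zeta,\zeta)\ge c_0\|\zeta\|^2$ on $\Xi^\pm$ and the following holds. Given $\varsigma\in\R$ there is $\xi^0=(\e_ja^0,0,0,\e_jd^0)$, with $a^0=-\ell hv_{ss}/v_s$ and $|d^0|\lessapprox\ell$, such that
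\begin{equation}\label{dF}
dF(\xi^0+\zeta)\xi'-\varsigma\ell\sum_j\e_ja_j'=M(\zeta,\xi')+o(\rho)\|\xi'\|
\end{equation}
uniformly for $\xi'\in\Xi$ and $\|\zeta\|\le2\rho$, where $\rho=\ell^{3/4}$ or $\rho=\ell^{5/4}$. Moreover $\partial_{a_0}F(\xi^0+\zeta)=\varsigma\ell+O(\rho)$.
\end{proposition}
\noindent The constant $\varsigma$ accounts for the reaction of the crown. It is fixed after \eqref{psi}.

\subsection{A small critical value}
Let $\Pi=\sum_jq_j|y-y_j|^{-1}$. For $\xi=\xi^0+\zeta$ as above, \eqref{norms} shows that $(\kappa\ell)^{-1}(Q+\Pi)(y_0+\ell p)$ converges in $C^1$, for $p$ near $(0,\frac12,0)$, to
$$V_\infty(p)=\beta(h+p_1)+S\big(|(p_1,p_3)|,p_2-\tfrac12\big)-S\big(|(D+p_1,p_3)|,p_2\big).$$

\begin{lemma}\label{saddle}
$V_\infty$ has a nondegenerate critical point $p_*$ with $|p_*-(0,\frac12,0)|<10^{-3}$ and $V_\infty(p_*)\ne0$.
\end{lemma}
\begin{proof}
On the segment $p=(p_1,\frac12,0)$, $|p_1|\le\frac1{10}$, symmetry gives $\partial_2V_\infty=\partial_3V_\infty=0$ and a diagonal Hessian. The first line of \eqref{S} gives $S''(r),\,S'(r)/r\ge13$ for $r\le\frac1{10}$. By the second line, the last term of $V_\infty$ has second derivatives smaller than $1$. Hence $\partial_{11}V_\infty,\partial_{33}V_\infty\ge12$, and $\partial_{22}V_\infty<0$ because $V_\infty$ is harmonic. At $p_1=0$, \eqref{K} and $\beta h=S(D)$ show that $\partial_1V_\infty$ and $V_\infty-S(0)$ are smaller than $10^{-3}$. Since $S(0)=-4\log2$, the lemma follows.
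\end{proof}

\section{The perturbative setting}\label{s3}
Write $\E(u)=-\Delta u-\lambda u-u^5$. Orthogonality of functions is always meant in $L^2$.

\subsection{The background}
In case (II) let $\bar u$ be an isolated least energy solution, with sign chosen so that it is negative somewhere. In the other cases let $\bar u=0$. Let $K$ be the Dirichlet kernel of $-\Delta-\lambda-5\bar u^4$. By unique continuation there is a space $\Y_0\subset C_c^\infty(\Omega)$ dual to $K$, supported in a small ball as close to $\partial\Omega$ as we wish. For small $\tau\in K$ the implicit function theorem gives smooth functions $u_\tau=\bar u+\tau+o(\tau)$ with
$$\E(u_\tau)\in\Y_0,\qquad u_\tau-\bar u-\tau\perp\Y_0.$$
In case (I) we have $K=\Y_0=\{0\}$ and $u_\tau=0$.

\begin{lemma}\label{ground}
If $\lambda\notin\sigma$ and $\min\phi<0$, a least energy solution exists. In case (II), $\tau=0$ is a strict local minimum of $J(u_\tau)$.
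\end{lemma}

\noindent Let $L_\tau=-\Delta-\lambda-5u_\tau^4$. Define $w=Gg\in H_0^1(\Omega)$ by $L_\tau w-g\in\Y_0$ and $w\perp\Y_0$. The kernel of $G$ is symmetric; we extend it by zero and put $H=|x-x'|^{-1}-4\pi G$. Near the diagonal, $H$ is $\frac12(\lambda+5u_\tau^4)|x-x'|$ plus a Lipschitz function. Elliptic estimates give
\begin{equation}\label{H}
|H|\lesssim|x-x'|^{-1},\qquad|H|+|\nabla_{x'}H|\lesssim\langle x\rangle^{-1}\quad\hbox{for $x'$ in a compact subset of }\Omega.
\end{equation}

\subsection{The cluster}
Given $\bar x\in\Omega$, $\mu>0$, $P\in\R^3$ and $R\in SO(3)$, we transplant functions $w$ and sources $g$ by
\begin{equation}\label{mob}
x=\bar x+\mu R\frac{y-P}{|y-P|^2},\qquad\hat w(y)=\frac{\mu^{1/2}}{|y-P|}w(x),\qquad\hat g(y)=\frac{\mu^{5/2}}{|y-P|^5}g(x).
\end{equation}
This preserves $\int gw$ and the relation $w=\G g$. With $V=\G\hat g$ we have
\begin{equation}\label{mom}
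\begin{gathered}
\int g=4\pi\mu^{1/2}V(P),\qquad\int(x-\bar x)g=4\pi\mu^{3/2}R\nabla V(P),\\
\int|x-\bar x|^k|g|=\mu^{k+1/2}\int\frac{|\hat g|}{|y-P|^{k+1}}.
\end{gathered}
\end{equation}
Put $U_j=U_{q_j,y_j}$ and $B_j=B_{\ell/10}(y_j)$. A \emph{cluster} is $W=Q+\sum_{j\in\JJ'}U_j$, transplanted by \eqref{mob}, where $\xi=\xi^0+\zeta$ and $\|\zeta\|\le2\rho$. The remaining data are chosen as follows.

\smallskip\noindent\emph{Case (I).} We take $\JJ'=\JJ$ and $\rho=\ell^{3/4}$, and use one or two clusters with distinct centers $\bar x_i$. The second may be multiplied by $-1$. Each has its own $n_i,\zeta_i,R_i$, and $\ell_i/\ell\to\alpha_i$, where $\ell=\ell_1$, $\alpha_1=1$ and $\alpha_2=\alpha>0$ is fixed. We set
$$\mu_i=t_i\ell^2,\qquad P_i=y_0+\ell_ip_i,\qquad t_i>0,\quad p_i\hbox{ near }p_*.$$
The index $i$ is omitted when possible.

\smallskip\noindent\emph{Cases (II) and (III).} We take $\JJ'=\JJ\setminus\{0\}$, $\rho=\ell^{5/4}$ and one cluster, with $u_\tau(\bar x)<0$ and
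\begin{equation}\label{match}
\mu=\frac{q_0^2}{u_\tau(\bar x)^2},\qquad P=y_0-\mu R^T\frac{\nabla u_\tau(\bar x)}{u_\tau(\bar x)}.
\end{equation}
In case (III) we write $\tau=\ell^{4/5}\tau'$ with $\tau'(\bar x)<0$. Thus $\mu\asymp\ell^4$ in case (II), and $\mu\asymp\ell^{12/5}$ in case (III). By Taylor's formula, $u_\tau$ replaces the missing bubble:
\begin{equation}\label{u0}
|\hat u_\tau|\lesssim\frac{\ell^2}{\mu+|y-P|},\qquad\hat u_\tau=\frac{q_0}{|y-y_0|}+O\Big(\frac{\ell^2\mu^2}{|y-P|^3}\Big)\quad\hbox{for }|y-P|\ge C\mu.
\end{equation}
This expansion may be differentiated in $y$ and in the parameters.

\smallskip\noindent In all cases the parameters $\bar x,t,p,\tau,\tau'$ range in compact sets, and $\bar x$ stays away from the support of $\Y_0$.

\subsection{The projected problem}
Choose $Y_1,\dots,Y_4\in C_c^\infty(\R^3)$ dual to the kernel of $\Delta+5U^4$ and orthogonal to $U$, with a rotation invariant span. Choose $Y^Q_k\in C_c^\infty(\R^3\setminus\CC)$ dual to the kernel of $\Delta+5Q^4$ and orthogonal to $Q$, with a span invariant under rotations about the axis and under $z\mapsto-z$. To get them, multiply the span of the kernel and of the solution by an invariant cut-off, and take a dual basis. With $\nu_j=q_j^2/\sqrt3$, let
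$$\hat\Y=\operatorname{span}\big\{Y_k^Q,\ Y_k((\cdot-y_j)/\nu_j):\ j\in\JJ'\big\},$$
and let $\Y$ be the corresponding space of sources on $\Omega$, summed over the clusters. We first solve
\begin{equation}\label{proj}
u\in H_0^1(\Omega),\qquad\E(u)\in\Y_0\oplus\Y,\qquad u-u_\tau\perp\Y_0,\qquad u\perp\Y.
\end{equation}

\section{The finite-dimensional reduction}\label{s4}
The two propositions of this section are proved in the Appendix.

\subsection{The remainder term: solving problem \eqref{proj}}
We measure sources with the weight
$$\w=\ell^2\jy^{-5}+\ell\sum_{j\in\JJ'}U_j^41_{B_j}+\frac{\ell^8\,1_{B_0}}{(\mu+|y-P|)^3},$$
where the last term is omitted in case (I).

\begin{proposition}\label{rem}
For large $n$, problem \eqref{proj} has a solution $u=u_\tau+Gg$ which is $C^1$ in the parameters. The source $g$ has one term for each cluster, and this term satisfies
$$\hat g=Q^5+\sum_{j\in\JJ'}U_j^5+\eta,\qquad|\eta|\lesssim\w.$$
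At a critical point of $\wJ=J(u)$, the function $u$ is a sign-changing solution of \eqref{BN} with $J(u)\ge cn$.
\end{proposition}

\subsection{The reduced problem: proof of Theorem \ref{main}}
In case (I) let $\mathcal M_{ii}=\phi(\bar x_i)$ and $\mathcal M_{12}=\mathcal M_{21}=-4\pi G_\lambda(\bar x_1,\bar x_2)$. With $\pm$ the sign of the cluster, define
$$\Psi(\bar x,t,p)=2\pi\,\mathsf z\cdot\mathcal M\mathsf z-\frac\lambda2m_0|t|^2,\qquad\mathsf z_i=\pm\kappa\alpha_i\sqrt{t_i}\,V_\infty(p_i).$$

\begin{proposition}\label{red}
The following expansions hold uniformly in the parameters.
\begin{itemize}
\item[(i)] For each cluster, $\partial_\zeta\wJ\,\xi'=-4\pi\kappa^2\ell^3\,[M(\zeta,\xi')+o(\rho)\|\xi'\|]$.
\item[(ii)] In case (I), $\nabla_{(\bar x,t,p)}\wJ=\ell^4(\nabla\Psi+o(1))$.
\item[(iii)] In the other cases $\nabla\wJ=\nabla[J(u_\tau)-\frac\lambda2m_0\mu^2]+o(\mu^2)$. Here $\mu$ is given by \eqref{match}, and the gradient is taken in $(\tau,\bar x)$ in case (II) and in $(\tau',\bar x)$ in case (III).
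\end{itemize}
\end{proposition}

\noindent We locate critical points by Wa\.zewski's principle, see \cite{Co}. A \emph{block} for a $C^1$ function $f$ is a compact manifold with corners $\mathcal B$, whose faces are divided into exit and entrance faces, with the following property. At each boundary point some vector $Z$ with $df(Z)<0$ points strictly outwards across the exit faces, and strictly inwards across the entrance faces, that contain the point. The block is \emph{essential} if $H_*(\mathcal B,\mathcal B^-;\Z_2)\ne0$, where $\mathcal B^-$ is the union of the exit faces.

An essential block contains a critical point. Otherwise a partition of unity extends $Z$ to a smooth field on $\mathcal B$ with $df(Z)<0$, whose flow deforms $\mathcal B$ onto $\mathcal B^-$. Note also that the block condition for a product may be checked one factor at a time, and that the product of essential pairs is essential by the K\"unneth formula.

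\begin{proof}[\bf Proof of Theorem \ref{main}]
By Propositions \ref{ladder} and \ref{red}(i), the set $\{\|\zeta^+\|\le\rho,\ \|\zeta^-\|\le\rho\}$ is an essential block in the variable $\zeta$, with $Z=\zeta^+-\zeta^-$, whatever the other parameters are. The factor $SO(3)$ has no boundary. By Proposition \ref{rem} it suffices to find an essential block, independent of $n$, in the remaining variables.

\medskip\noindent\emph{Case (III).} Since $\partial_\tau J(u_\tau)\dot\tau=-\int u_\tau^5\dot\tau$, the gradient of $\ell^{-24/5}\wJ$ converges to that of
$$-\frac16\int_\Omega(\tau')^6-\frac\lambda2m_0\kappa^4\,\tau'(\bar x)^{-4}\qquad\hbox{on }\{\tau'(\bar x)<0\}\subset K\times\Omega.$$
A nonempty regular superlevel set of this function is compact. It is an essential block, with the whole boundary as exit set.

\medskip\noindent\emph{Case (II).} For $\bar x$ take a nonempty regular set $\{\bar u\le-\delta\}$, $\delta>0$, with exit boundary. For $\tau$ take the component of $0$ in a sufficiently low regular sublevel set of $J(u_\tau)$, with entrance boundary. This is possible by Lemma \ref{ground}, and the block conditions follow from Proposition \ref{red}(iii).

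\medskip\noindent\emph{Case (I).} We use one cluster if $\min\phi>0$. If $\min\phi=0$ we use two, in a region where $G_\lambda(\bar x_1,\bar x_2)\neq0$, with signs such that $\mathcal M_{12}\mathsf z_1\mathsf z_2>0$. At $p_i=p_*$, after multiplying $\Psi$ and $t$ by positive constants, $\Psi$ becomes respectively
$$t\phi-\tfrac12t^2,\qquad t_1\phi_1+\alpha^2t_2\phi_2+2\alpha|\mathcal M_{12}|\sqrt{t_1t_2}-\tfrac12|t|^2,$$
where $\phi_i=\phi(\bar x_i)$. These functions of $t$ are strictly concave. They have a nondegenerate maximum $\Psi_*(\bar x)$ at a point $t_*(\bar x)$ with positive entries. Near this point $\nabla_{p_i}\Psi$ is a positive multiple of $\nabla V_\infty^2(p_i)$.

Suppose we have an essential block for $\Psi_*$. Multiply it by a small ball in the variable $t-t_*(\bar x)$, and by much smaller cubes around $p_*$. By Lemma \ref{saddle} the product is an essential block for $\Psi$, and hence for $\wJ$. It remains to treat $\Psi_*$.

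If $\min\phi>0$, then $\Psi_*=\phi^2/2$ is proper. If $\min\phi=0$ and $\lambda<\lambda_1$, then $G_\lambda>0$ and $\Psi_*$ is proper on $\{\bar x_1\ne\bar x_2\}$. In both situations a regular sublevel set is an essential block without exit faces.

Finally let $\min\phi=0$ and $\lambda>\lambda_1$. Let $A=\{\phi=0\}$, a compact real analytic set of dimension $k\le2$, and let $f=\mathcal M_{12}$. We use two classical facts.
\begin{itemize}
\item $A$ carries a mod $2$ fundamental cycle \cite{BH}.
\item $A$ has a finite smooth stratification satisfying Thom's condition: if $x_m\to x\in A$, every limit of $\nabla\phi(x_m)/|\nabla\phi(x_m)|$ is normal to the stratum of $x$ \cite{Loi}.
\end{itemize}
Take a smooth point $x_1^*$ of $A$ of dimension $k$. Testing $G_\lambda(x_1^*,\cdot)$ with the first eigenfunction gives a point $x_2^*$ with $f(x_1^*,x_2^*)>0$. Choose $f_0\in(0,f(x_1^*,x_2^*))$ to be a regular value of $f$ on the product of each stratum with $\Omega$. For a small regular value $\delta>0$ of $\phi$, the set
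$$\mathcal B=\{\phi_1\le\delta,\ f\ge f_0\}$$
is compact and misses the diagonal. We declare $\{f=f_0\}$ to be its exit face.

By Thom's condition and compactness, at each point of this face there is a unit vector $Z'$ with $d\phi_1(Z')=0$ and $df(Z')\le-c<0$. The equations for $t_*$ show that $\mathsf r=\sqrt{t_2/t_1}$ satisfies $\mathsf r^4\le1+\alpha\mathsf r\phi_2/f$. So $\mathsf r\le2$ on $\mathcal B$ when $\alpha$ is small. Moreover $d\Psi_*$ is a positive multiple of
$$df+\frac1{2\alpha\mathsf r}\,d\phi_1+\frac{\alpha\mathsf r}2\,d\phi_2.$$
For small $\alpha$ we may therefore use $Z'$ on the exit face, $-\nabla\phi_1$ on $\{\phi_1=\delta\}$, and $Z'$ plus a small multiple of $-\nabla\phi_1$ at the corners. Thus $\mathcal B$ is a block.

The set $(A\times\Omega)\cap\mathcal B$ is a relative cycle. Let $\mathcal D$ be a small $(3-k)$-disc normal to $A$ at $x_1^*$, on which $f(\cdot,x_2^*)>f_0$. We may assume $\delta<\min_{\partial\mathcal D}\phi$. Then $\mathcal D\times\{x_2^*\}$ misses the exit face, has its boundary outside $\mathcal B$, and meets the cycle once, transversally. Hence $\mathcal B$ is essential.
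\end{proof}

\section{Appendix}\label{s5}

\subsection{The spectrum of the straight zigzag}
Let $F_0(a,b,d)$ be the double sum in the second line of \eqref{F} at $c=0$, minus $\beta\sum(1+a_j)(h+d_j)$. Let
$$k(s,t)=\big(\tfrac4{\ell^2}\sin^2\tfrac{\ell s}2+\tfrac4{\ell^2}\sinh^2\tfrac{\ell t}2\big)^{-1/2}.$$
Below, $k$ and its derivatives are evaluated at $(j,0)$ for integer $j$ and at $(j,D)$ otherwise, and the sums are over $j\in\JJ\setminus\{0\}$. On the modes $(a\cos j\theta,-b\sin j\theta,d\cos j\theta)$ the Hessian of $F_0$ at $0$ has the entries
\begin{equation}\label{symb}
\begin{aligned}
M_{aa}&=\textstyle\sum\e_jk\cos j\theta,&M_{ad}&=\textstyle-\beta-\sum k_t(1+\cos j\theta),\\
M_{ab}&=\textstyle-\sum\e_jk_s\sin j\theta,&M_{bd}&=\textstyle\sum k_{st}\sin j\theta,\\
M_{bb}&=\textstyle\sum\e_jk_{ss}(1-\cos j\theta),\quad&M_{dd}&=\textstyle\sum k_{tt}(\e_j-\cos j\theta).
\end{aligned}
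\end{equation}
Put also $M_{cc}=-\sum\e_jk^3(1-\cos j\theta)$. The \emph{flat} symbols are given by the same formulas with $k=(s^2+t^2)^{-1/2}$ and $j\in\frac12\Z\setminus\{0\}$.

\begin{lemma}\label{flat}
The flat matrix \eqref{symb} is invertible for $0<\theta<2\pi$. If its $b$-row and $b$-column are divided by $\theta$, its inverse stays bounded as $\theta\to0$. The flat $M_{cc}$ is at most $-c\theta^2$ near $0$. It has exactly one zero $\theta_*$ in $(0,2\pi]$, which is simple and lies in $(2\pi-1,2\pi)$.
\end{lemma}
\begin{proof}
Let $0<\theta\le\pi$. We treat the frequency $\theta$ (upper signs) and the frequency $2\pi-\theta$ (lower signs, with $b$ replaced by $-b$) together. Set
$$\mathsf A=-2\log(2\sin\tfrac\theta2),\qquad\mathsf C=\int_0^\theta\mathsf A,\qquad\mathsf B=2\int_0^\theta\mathsf C,$$
and $\theta_m=\theta-2\pi m$, $g_m=2(-1)^mK_0(|\theta_m|D)$. Primes on $g_m$ denote $\partial_D$. By Poisson summation, the quadratic form of \eqref{symb} is
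\begin{align*}
\mathfrak q_\pm={}&\mathsf Aa^2+2\mathsf Cab+(\mathsf B-T_0(0))b^2+(S''(D)-\tfrac12\mathsf B)d^2\\
&\mp\sum_{m\in\Z}\big[g_m(a+\theta_mb)^2+2g_m'(a+\theta_mb)d+g_m''d^2\big].
\end{align*}
Here we use the first of the following sums over $m\ne0$:
\begin{gather*}
T_0=-\sum(2\pi m)^2g_m,\qquad T_1=\sum2\pi m\,g_m',\qquad T_2=-\sum g_m'',\\
T_3=-\sum\theta_m^2g_m,\qquad T_4=\sum\theta_mg_m.
\end{gather*}
Note that $T_3(0)=T_0(0)$ and $S''(D)=-2D^{-2}+T_2(0)$.

\smallskip\noindent\emph{Step 1: the small terms.} The $T_i$ extend holomorphically to the disc $|\theta|\le\pi$. There, for $m\ge1$, the number $\omega=2\pi m\pm\theta$ satisfies $|\omega|^2\le\frac43(\operatorname{Re}\omega)^2$. Also $|K_0^{(i)}(\omega D)|\le|K_0^{(i)}(D\operatorname{Re}\omega)|$. By \eqref{K}, the even functions $T_0,T_2,T_3$ are bounded by $0.26$ on the disc and by $10^{-3}$ at $0$, and the odd function $T_4$ is bounded by $0.03$. The Schwarz lemma gives
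$$|T_i(\theta)-T_i(0)|\le0.03\,\theta^2\quad(i=0,2,3),\qquad|T_4|\le0.01\,\theta.$$
For real $\theta$ let $\Theta=8\pi^2\sum_{m\ge1}m^2K_0((2\pi m-\theta)D)$. Since $e^tK_0(t)$ decreases, the first term dominates and $T_0\ge0.99\,\Theta$. Since $(tK_1)'=-tK_0$, pairing $m$ with $-m$ gives $|T_1|\le2D\theta\Theta$. With \eqref{K} we obtain
$$|T_1|\le4\theta T_0,\qquad0<T_0\le0.13,\qquad T_0\le0.016\ \hbox{ if }\theta\le2.$$

\smallskip\noindent\emph{Step 2: the main terms.} From $\mathsf A\ge-2\log\theta$ we get $\mathsf B\ge\theta^2(3-2\log\theta)$. Since $K_0(t)+\log t$ increases,
$$\mathsf B-\theta^2g_0\ge\theta^2(3-2\log\pi-2K_0(\pi D))\ge0.7\,\theta^2.$$
With $t=\theta D$ we have $g_0''=2D^{-2}(t^2K_0+tK_1)>0$ and $1-tK_1\ge t^2K_0/2$. Hence $g_0''-2D^{-2}\le\theta^2g_0/2$. Finally
$$\mathsf N:=\mathsf A\theta^2-2\mathsf C\theta+\mathsf B=-\int_0^\theta t^2\cot\frac t2\,dt\le-\int_0^\theta2t\Big(1-\frac{t^2}{\pi^2}\Big)dt\le-\frac{\theta^2}2.$$

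\smallskip\noindent\emph{Step 3: the signature.} On the plane $a=-\theta b$ we have $\mathfrak q_\pm=-E_\pm b^2\pm2T_1bd-E'_\pm d^2$, where
$$E_\pm=-\mathsf N+T_0(0)\mp T_0,\qquad E_\pm'=-S''(D)+\tfrac12\mathsf B\pm g_0''\mp T_2.$$
Steps 1 and 2 give
$$E_\pm\ge0.47\theta^2,\qquad E'_\pm\ge0.32\theta^2,\qquad E_-\ge T_0,\qquad E_+'\ge0.5.$$
For $\theta\ge2$ the first two bounds imply $E_\pm E'_\pm\ge0.6\theta^2>T_1^2$. For $\theta\le2$ we have $T_1^2\le0.26\theta^2T_0<E_\pm E_\pm'$. So $\mathfrak q_\pm$ is negative definite on this plane.

On the other hand $\mathfrak q_+(0,1,0)\ge0.67\theta^2$. For $\theta\ge\frac12$ we have $\mathfrak q_-(0,1,0)\ge0.67\theta^2-0.002>0$, and for $\theta\le\frac12$ we have $\mathfrak q_-(1,0,0)\ge\mathsf A-0.01>0$. Thus $\mathfrak q_\pm$ has signature $(1,2)$. As $\theta\to0$, the bounds for $\mathfrak q_+$ are uniform in the variables $(a,\theta b,d)$.

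\smallskip\noindent\emph{Step 4: the vertical mode.} In the same way,
$$M_{cc}(\theta)=-\frac{\mathsf B}2+\int_0^\theta(tg_0+T_4)\,dt,\qquad M_{cc}(2\pi-\theta)=-\frac{\mathsf B}2+\frac{2\beta}D-\int_0^\theta(tg_0+T_4)\,dt.$$
The half-integers contribute at most $2\beta/D<1.2$ to $M_{cc}$, and $\mathsf B\ge3$ on $[1,\pi]$. So $M_{cc}<0$ on $[1,2\pi-1]$. For $t\le\theta\le1$ the inequality $K_0(tD)\le K_0(\theta D)+\log(\theta/t)$ gives $M_{cc}(\theta)\le(K_0(D)-0.99)\theta^2\le-0.8\theta^2$. Finally $M_{cc}(2\pi-\theta)$ is positive at $\theta=0$, and on $(0,1]$ its derivative is at most $-\mathsf C+0.01\theta<0$.
\end{proof}

\subsection{The closed zigzag: proof of Proposition \ref{ladder}}
Let $M$ be the direct sum of $d^2F_0(0)$ and of the following form in $c$:
\begin{equation}\label{Mc}
\sum_\theta(M_{cc}-\ell^2\mathcal J)|\hat c|^2-\frac{\ell v_{zz}}\kappa\sum_j\e_jc_j^2,\qquad\mathcal J=\frac h\kappa\Big(v_{szz}-\frac{v_{ss}v_{zz}}{v_s}\Big).
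\end{equation}
By \eqref{jac}, $\mathcal J>0$.

\smallskip\noindent\emph{Step 1: the splitting.} Multiply \eqref{symb} on both sides by $\operatorname{diag}(\Lambda^{-1/2},\theta^{-1},\Lambda^{1/2})$. We claim that the result and its inverse are bounded uniformly in $n$ and $\theta$.

On $(0,2\pi-\delta]$ the rescaled sums have uniformly small tails. For $M_{aa}$ this is Abel summation. The terms of $M_{ab}/\theta$, $M_{bb}/\theta^2$ and $M_{cc}/\theta^2$ have the form $\e_jf(j)+O(|j|^{-3})$ with $|f|\lesssim|j|^{-1}$ and $|f'|\lesssim j^{-2}$. The other sums converge absolutely. So the rescaled symbols converge uniformly to the flat ones, and Lemma \ref{flat} applies.

At $\theta=0$ the variable $b$ is absent, and the determinant tends to $2S(D)S''(D)-\beta^2<0$. If $\theta'=2\pi-\theta\to0$ and $n\to\infty$, then
$$M_{aa}=4\Lambda+O(1),\quad M_{ad}\to-\beta,\quad M_{bb}\to-2T_0(0),\quad M_{ab}\to0,\quad M_{bd},M_{dd}=O(\theta').$$
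The rescaled matrix again has an invertible limit. This proves the claim, and we split the variables $(a,b,d)$ by the sign of the eigenvalues.

For $c$ we put $|\theta|>\theta_*$ in $\Xi^+$ and $|\theta|<\theta_*$ in $\Xi^-$. The symbol $M_{cc}$ differs from the flat one by $O(\ell^2\log n)$, while $||\theta|-\theta_*|\ge\ell/4$. Together with the convergence of $M_{cc}/\theta^2$, this shows that the first sum in \eqref{Mc} has the required signs. The second sum couples $\theta$ with $\theta\pm2\pi$, so it vanishes on $\Xi^+$. On $\Xi^-$ it only couples frequencies that are away from $0$, and at most one in each pair is close to $\pm\theta_*$. Hence it is $O(\ell^{1/2})\|c\|^2$ there.

\smallskip\noindent\emph{Step 2: the terms without $c$.} The function $k(s,0)-1/s$ equals $\ell\chi(\ell s)$, with $\chi$ smooth on $[0,\pi]$ and $\chi(0)=0$. Summing by parts, we get
$$\sum\e_jk=S(D)+O(\ell^2\log n),\qquad-\sum k_t=\beta+O(\ell^2\log n).$$
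Since $S(D)=\beta h$, the $a$- and $d$-components of $dF_0(0)$ are $O(\ell^2\log n)$. Its $b$-components vanish by symmetry. Taylor expansion of $v$ gives
$$F(a,b,0,d)=F_0-\frac{\ell v_{ss}}{2\kappa}\sum\e_j(1+a_j)(h+d_j)^2+\sum O_{C^1}(\ell^2),$$
where the last terms depend only on $(a_j,d_j)$. At $\theta=2\pi$ we have exactly $M_{ad}=-\beta$ and $M_{ab}=M_{bd}=M_{dd}=0$. We define $\xi^0$ by
$$-\beta a^0=\ell hv_{ss}/\kappa,\qquad M_{aa}(2\pi)a^0-\beta d^0=\ell(\varsigma+h^2v_{ss}/2\kappa).$$
Then $d^2F_0(0)\xi^0$ cancels the alternating terms of order $\ell$ in \eqref{dF}. What remains of the terms listed so far is $\lessapprox\ell^{3/2}\|\xi'\|$.

The pair $(i,i+m)$ contributes to $F_0$ a function of $a_i,a_{i+m},d_i,d_{i+m}$ and $(b_{i+m}-b_i)/m$ whose derivatives are $O(1/|m|)$. At $\xi^0+\zeta$, as sequences in $i$, these arguments have $|\cdot|_\infty\lessapprox\ell+\rho$ and $|\cdot|_2\lessapprox\ell^{1/2}$. The sum over $m$ costs a logarithm. So the Taylor remainder of $dF_0$ is $\lessapprox(\ell+\rho)\ell^{1/2}\|\xi'\|=o(\rho)\|\xi'\|$.

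\smallskip\noindent\emph{Step 3: the terms with $c$.} The rest of the pair term is $|m|^{-1}\Gamma\gamma^2$. Here $\gamma=(c_{i+m}-c_i)/m$, and $\Gamma$ has bounded derivatives as a function of the previous arguments, of $s_i+s_{i+m}$ and of $\gamma^2$. By \eqref{norms}, $|\gamma|_\infty\lessapprox\rho$ and $|\gamma|_2\lesssim\ell^{-1/2}\rho$. Freezing $\Gamma$ at $\xi^0$ therefore changes the differential by $\lessapprox(\ell^{-1/2}\rho^2+\ell^{-1}\rho^3)\|\xi'\|$.

At $\xi^0$ we have $\Gamma=\Gamma_m^0+\e_i\Gamma_m^1+\Gamma^2$, where $\Gamma_m^0$ produces $M_{cc}$, $|\Gamma_m^1|\lessapprox\ell$ and $|\Gamma^2|\lessapprox\ell^2$. The second term couples $\theta$ with $\theta\pm2\pi$, so it contributes $\lessapprox\ell^{1/2}\rho\|\xi'\|$. The third contributes $\lessapprox\ell\rho\|\xi'\|$.

The derivative in $c_j$ of the last sum in \eqref{F} is
\begin{multline*}
-\frac\ell\kappa\e_j(1+a_j)c_j\big[v_{zz}+\e_j\ell(h+d_j)v_{szz}+O(\ell^2)\big]\\
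=-\Big[\frac{\ell v_{zz}}\kappa\e_j+\ell^2\mathcal J+O(\ell|a_j-\e_ja^0|)+o(\ell^2)\Big]c_j .
\end{multline*}
By \eqref{norms} the two errors contribute $O(\ell^{-1/2}\rho^2)\|\xi'\|$ and $o(\rho)\|\xi'\|$. The derivatives of that sum in $a_j$ and $d_j$ depend on $c$ through $O(\ell c_j^2)$, which contributes $\lessapprox\ell^{-1/2}\rho^2\|\xi'\|$.

All these errors are $o(\rho)\|\xi'\|$, and \eqref{dF} follows. For the last assertion, take for $\xi'$ the unit vector of $a_0$. Its norm is bounded, and so is the form $M$ in the variables $(a,b,d)$. \qed

\subsection{The background: proof of Lemma \ref{ground}}
Existence is known \cite{BN,CP,Dr}. We recall an argument because we need the characterization on the Nehari--Pankov set, as in \cite{SWW}. Let $\Sigma=\sup\{\int fG_\lambda f:\|f\|_{6/5}=1\}$, and let $\Sigma_0$ be the same quantity for $\G$. Testing with $f=U_{q,x}^5$ gives $\int fG_\lambda f=\int U^6-4\pi\phi(x)q^2+o(q^2)$, so $\Sigma>\Sigma_0$.

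By Ekeland's principle there is a maximizing sequence with $G_\lambda f_m-\Sigma f_m^{1/5}\to0$ in $L^6$. A subsequence converges almost everywhere to some $f$. With $t=\int|f|^{6/5}$, the Brezis--Lieb lemma gives $\Sigma\le\Sigma t^{5/3}+\Sigma_0(1-t)^{5/3}$. Hence $t=1$, and $\Sigma^{-1/4}f^{1/5}$ is a solution with energy $\frac13\Sigma^{-3/2}$.

Let $E^-$ be the negative space of $-\Delta-\lambda$, and let $\mathcal P$ be the set of $u\ne0$ such that $J'(u)$ vanishes on $E^-+\R u$. For $u\in\mathcal P$ the function $u-G_\lambda u^5$ is orthogonal to $E^-$. So the quadratic form of $-\Delta-\lambda$ is nonnegative on it, which reads $\int u^5G_\lambda u^5\ge\int u^6$. Hence $J\ge\frac13\Sigma^{-3/2}$ on $\mathcal P$. Thus least energy solutions exist and minimize $J$ on $\mathcal P$.

For $e\in E^-$ we compute
$$J''(\bar u)[t\bar u+e]^2=\int(|\nabla e|^2-\lambda e^2-\bar u^4e^2)-4\int\bar u^4(t\bar u+e)^2,$$
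which is negative definite. Let $T$ be the projection of $E^-\oplus\R\bar u$ to $\Y_0^\perp$ along $K$. By the implicit function theorem, $u_\tau+T$ meets $\mathcal P$ near $\bar u$. On $u_\tau+T$ the functional $J$ is concave near $\bar u$ and critical at $u_\tau$. So $J(u_\tau)\ge J(\bar u)$. If equality holds, then $\tau$ is a critical point of $J(u_\tau)$ and $u_\tau$ is a solution. Since $\bar u$ is isolated, $\tau=0$. \qed

\subsection{The remainder term: proof of Proposition \ref{rem}}
\emph{Step 1: the field of the zigzag.} If $\chi$ is of class $C^2$ on the $2\ell$-neighborhood of $\CC$, then
\begin{equation}\label{test}
\sum_{j\in\JJ}q_j\chi(y_j)=\ell^2\varrho(\chi)+o(\ell^{3/2}\rho)\|\chi\|_{C^2},\qquad\varrho(\chi)=-2\kappa h\int_\CC\Big(\partial_s-\frac{v_{ss}}{v_s}\Big)(\sqrt r\chi).
\end{equation}
To see this, expand at the points $\vartheta=\ell j$ of $\CC$. At $\zeta=0$ the errors are $\lessapprox\ell^3$, and the second order terms are always $O(\ell^3)$. The displacements in $\zeta$ contribute $O(\ell^2\rho)$, after pairing $j$ with $j+\frac12$. The charges in $\zeta$ contribute $-\kappa\ell^2\sum\e_ja_j\chi_j$, where $\chi_j$ are the values on $\CC$. The frequencies $|\theta|\ge\ell^{1/2}$ of $(\chi_j)$ have bounded norm. The others have norm $O(\ell^{-1/2})$, and are paired with frequencies of $a$ at which $\Lambda\ge c\log n$. This proves \eqref{test}.

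Let $\mathsf d=\operatorname{dist}(y,\CC)$, and let $\Pi_j$ be $\Pi$ without its $j$-th term. Pairing neighbors, and using \eqref{norms} and \eqref{test}, we get
\begin{equation}\label{Pi}
|\Pi_j|\lesssim\ell\ \hbox{ if $y_j$ is the nearest center},\qquad|\Pi|\lesssim\ell^2(\mathsf d^{-1}+\mathsf d^{-3})\ \hbox{ if }\mathsf d\ge4\ell.
\end{equation}

\smallskip\noindent\emph{Step 2: the effect of the domain.} Write $\widehat{Gg}=\G\hat g-\HH\hat g$. Replace $H(x,x')$ by $H(x,\bar x)$ and use \eqref{H} and \eqref{mom}. This gives
\begin{equation}\label{HH}
|\HH\hat g|\lesssim\frac\mu{\mu+|y-P|}\Big(|\G\hat g(P)|+\mu\int\frac{|\hat g|}{|\cdot-P|^2}+\mu^2\sup_{B_{C\mu}(P)}|\hat g|\Big).
\end{equation}
The bracket is $O(\ell)$ for $\hat g=Q^5+\sum U_j^5$, and $O(\ell^2)$ for $|\hat g|\le\w$.

With two clusters, let $\Omega_i$ be the part of $\Omega$ closer to $\bar x_i$, and put $g=\sum1_{\Omega_i}g_i$. On $\Omega_i$ we include the field of the other cluster in $\HH\hat g$. Then \eqref{HH} holds there with the sum of the two brackets, so the clusters can be treated simultaneously. With one cluster, $\Omega_1=\Omega$.

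\smallskip\noindent\emph{Step 3: the linear problem.} Let $\mathcal V=5Q^4+5\sum_{\JJ'}U_j^41_{B_j}$, and let $\mathsf l(w)$ be the vector with entries
$$\ell^{-2}\int wY_k^Q,\qquad\ell^{-1}\int w(y_j+\nu_jy)Y_k(y)\,dy.$$
We claim that for $|f|\le\w$ and $|e|_\infty\le1$ the system
\begin{equation}\label{lin}
\eta-\mathcal V\G\eta-f\in\hat\Y,\qquad\mathsf l(\G\eta)=e
\end{equation}
has a unique solution, and that $|\eta|\lesssim\w$.

The corresponding system for $Q$ alone, in $\jy^{-5}L^\infty$, is Fredholm of index zero. It is injective, as one sees by testing with the kernel, so it is invertible. The same holds for $U$ alone in $\jy^{-4}L^\infty$, and it remains true if $U^4$ is cut off outside a large ball. Solve the problem for $U_j$ with datum $1_{B_j}f$, and the problem for $Q$ with the part of $f$ outside the balls. Add the solutions, and add $1_{B_0}f$ if $0\notin\JJ'$. Since
\begin{equation}\label{Gw}
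\G(1_{B_j}\w)\lesssim\ell^3|U_j|\quad(j\in\JJ),\qquad\G\w\lesssim\ell^2\jy^{-1}+\ell^3\sum_{\JJ'}|U_j|1_{B_j},
\end{equation}
the sum solves \eqref{lin} up to errors of relative size $O(\ell)$. A Neumann series gives a bounded right inverse. It is the inverse because \eqref{lin} has index zero.

\smallskip\noindent\emph{Step 4: the fixed point.} Let $w=Gg$ and $N(w)=(u_\tau+w)^5-u_\tau^5-5u_\tau^4w$. Problem \eqref{proj} amounts to $g-N(w)\in\Y$ and $u_\tau+w\perp\Y$. Since $\hat w=W+\G\eta-\HH\hat g$, this is \eqref{lin} with
$$f=\widehat{1_{\Omega_i}N(w)}-Q^5-\sum_{\JJ'}U_j^5-\mathcal V\G\eta,\qquad e=-\mathsf l(W+\hat u_\tau-\HH\hat g).$$
We claim that $(f,e)$ is bounded at $\eta=0$, and has Lipschitz constant $O(\ell)$ on each fixed ball of $\w L^\infty$. For $e$ this follows from \eqref{u0}, \eqref{Pi}, \eqref{HH} and the orthogonality of $Y_k$ to $U$ and of $Y_k^Q$ to $Q$. For $f$ we also use \eqref{Gw}, in three regions.
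\begin{itemize}
\item In $B_j$, $j\in\JJ'$, we have $|\hat w-U_j|+|\hat u_\tau|\lesssim\ell\lesssim|U_j|$. So $|f|\lesssim\ell U_j^4$, and its variation is $\lesssim\ell|U_j|^3\G\w+\ell^2U_j^4\lesssim\ell\w$.
\item In $B_0$, if $0\notin\JJ'$, we have $|\hat w|\lesssim\ell$. So $|f|\lesssim\ell^2(|\hat u_\tau|+\ell)^3\lesssim\w$. The variation of $\hat w$ is $O(\ell^2)$, and that of $f$ is $\lesssim\ell\w$.
\item Outside the balls, $|\hat w-Q|+|\hat u_\tau|\lesssim\ell\jy^{-1}$ and $|Q|\lesssim\mathsf d$. Hence $Q^4|\Pi|\lesssim\ell^2\jy^{-5}$ and $Q^4\mu/(\mu+|y-P|)\lesssim\mu\jy^{-5}$, which gives both bounds. The complement of $\Omega_i$ lies in $B_{C\mu}(P)$, where $Q^5+\sum U_j^5=O(\ell^5)$.
\end{itemize}
The contraction principle gives $\eta$. The same estimates show that the linearization of \eqref{proj} is injective. It has index zero, so $u$ is $C^1$ in the parameters by the implicit function theorem and local uniqueness.

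\smallskip\noindent\emph{Step 5: the multipliers.} Write $\E(u)=Y^0+Y$ with $Y^0\in\Y_0$ and $Y\in\Y$. Consider a variation of the parameters which transports each group of constraints in $\Y$ by a conformal Killing field $X$. Differentiating the constraints gives
\begin{equation}\label{var}
\dot\wJ=\int Y^0\dot u_\tau-\int Y\,Xu.
\end{equation}
For the $j$-th bubble, in the variable $y$, the field is $X=\dot y_j+2(\dot q_j/q_j)(y-y_j)$.

Rotating all the $y_j$ and $P$ about the axis, and compensating with $R$, does not change \eqref{proj}. So at a critical point the condition $\sum b_j=0$ can be dropped. Then $\wJ$ is stationary in $\tau$, in $(q_j,y_j)$ for $j\in\JJ'$, and in the ten parameters of \eqref{mob}. Varying $\tau$ gives $Y^0=0$. Since $\hat u=U_j+O(\ell)$ in $B_j$, varying $(q_j,y_j)$ shows that $\hat Y=0$ in $B_j$. Away from $\CC$ we have $\hat u\to Q$, and the functions $XQ$ span the kernel of $\Delta+5Q^4$. So varying \eqref{mob} gives $Y=0$.

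Finally $u$ contains at least $2n-1$ bubbles, of both signs, and $J(u)=\frac13\int u^6$. \qed

\subsection{The forces on the bubbles}\label{forces}
Let $\psi$ be the Newtonian potential of the part of $\eta$ outside the balls $B_j$, $j\in\JJ$. There $|Q|^3\Pi^2\lesssim\ell^3\jy^{-5}$ by \eqref{Pi}. The estimates above therefore give, outside the balls and modulo the $Y_k^Q$,
$$\eta=5Q^4(\Pi+\psi)+O(\ell^3\jy^{-5}),\qquad\int(\Pi+\psi)Y_k^Q=O(\ell^3).$$
Apply \eqref{test} to $\chi=Q^4(y)|y-\cdot|^{-1}$, whose $C^2$ norm is $O(\jy^{-5})$ for $\mathsf d\ge4\ell$. For $\mathsf d\le4\ell$ all these terms are $O(\ell^4)$. Inverting the linear problem for $Q$ we obtain
\begin{equation}\label{psi}
\psi=\ell^2\psi_0+o(\ell^{3/2}\rho)\quad\hbox{in }C^1.
\end{equation}
Here $\psi_0\in C^2$ is determined by $\varrho$ alone, is axisymmetric and is even in $z$. We take $\varsigma=\psi_0|_\CC/\kappa$.

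Put $\Phi_j=Q+\Pi_j+\ell^2\psi_0$. By \eqref{Gw}, \eqref{u0} and \eqref{psi},
\begin{equation}\label{hj}
\G(1_{B_j^c}\hat g)+1_{\{j\in\JJ'\}}\hat u_\tau=\Phi_j+o(\ell^{3/2}\rho)\quad\hbox{in }C^1(B_j).
\end{equation}
Vary $(q_j,y_j)$, $j\in\JJ'$, according to $\xi'$, keeping \eqref{mob} fixed. In $B_j$ we have $\hat Y=\hat g-\hat u^5+O(\ell^5)$. By \eqref{var} and \eqref{poh} this variation contributes
\begin{equation}\label{force}
-\int_{B_j}\hat g\,X\big(\G(1_{B_j^c}\hat g)+\hat u_\tau-\HH\hat g\big)+O(\ell^6|\xi_j'|).
\end{equation}
Since $\int_{B_j}|\eta|\lesssim\ell^5$ and $\int|U_j|^5|y-y_j|\lesssim\ell^6$,
\begin{equation}\label{force2}
\int_{B_j}\hat g\,X\Phi_j=4\pi\big(\dot q_j\Phi_j(y_j)+q_j\dot y_j\cdot\nabla\Phi_j(y_j)\big)+O(\ell^6|\xi_j'|).
\end{equation}
We call a term \emph{negligible} if it is $o(\ell^3\rho)\|\xi'\|$. By \eqref{norms}, $\sum|\xi_j'|\lesssim\ell^{-3/2}\|\xi'\|$, $\sum|a_j'|\lesssim\ell^{-1/2}\|\xi'\|$ and $|\xi'|_\infty\lesssim\ell^{-1/2}\|\xi'\|$. Hence the errors $O(\ell^6|\xi_j'|)$ are negligible. So is the effect of errors $\mathsf e_j$ in the potential, provided that on $B_j$
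\begin{equation}\label{negl}
|\mathsf e_j|=o(\ell^{3/2}\rho),\qquad|\nabla\mathsf e_j|\le o(\ell^{3/2}\rho)+C\ell^{9/5}\langle j\rangle^{-2}.
\end{equation}
Now sum the main terms of \eqref{force2} over all $j\in\JJ$. The part $Q+\Pi_j$ gives $4\pi\kappa^2\ell^3dF(\xi)\xi'$. Since $\partial_\vartheta\psi_0=0$ and $\partial_z\psi_0(y_j)=O(\ell)$, the part $\ell^2\psi_0$ gives $-4\pi\kappa^2\ell^4\varsigma\sum\e_ja_j'$ and negligible terms. By \eqref{dF} this is the expansion claimed in Proposition \ref{red}(i). It remains to account for $\HH\hat g$ and for the dependence of \eqref{mob} on $\xi$.

\subsection{The reduced energy: proof of Proposition \ref{red} in case (I)}
Consider one cluster, say with positive sign, and put $\bar x=0$. Let $B$ be a small fixed ball centered at $0$. Outside such balls $u=O(\ell^2)$ and $g=O(\ell^{10})$; we omit the terms of that order. By \eqref{mom} and the definition of $V_\infty$,
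\begin{equation}\label{mom2}
\mathsf q:=\frac1{4\pi}\int_Bg=\ell^2(\mathsf z+o(1)),\qquad\int_B|x||g|\lesssim\ell^3,\qquad\int_B|x|^2|g|\lesssim\ell^4,
\end{equation}
and $\nabla V(P)=\nabla(Q+\Pi)(P)+O(\ell^2)=\kappa\nabla V_\infty(p)+o(1)$.

We have $H_\lambda=\frac\lambda2|x-x'|+H_1$, with $H_1$ symmetric and locally $C^{2,1}$. Hence on $B$
\begin{equation}\label{dec}
u=\G(1_Bg)-\frac\lambda{8\pi}\int_B|x-x'|g(x')\,dx'+\mathcal R,
\end{equation}
where $\mathcal R=-\mathsf qH_1(\cdot,0)+4\pi\mathsf q'G_\lambda(\cdot,\bar x')+O(\ell^3)$ in $C^{1,1}$. The primed term comes from the other cluster, if there is one. In particular $\mathcal R(0)=-\ell^2((\mathcal M\mathsf z)_i+o(1))$. If the map \eqref{mob} moves with velocity $X$, then \eqref{var} and \eqref{poh} give
\begin{equation}\label{slow}
\dot\wJ=-\int_Bg\,X\mathcal R+\frac\lambda{48\pi}\iint_{B\times B}g(x)g(x')\big(\dv X(x)+\dv X(x')\big)|x-x'|.
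\end{equation}

\smallskip\noindent\emph{Translations.} For constant $X$ we get $\nabla_{\bar x}\wJ=-4\pi\mathsf q\nabla\mathcal R(0)+O(\ell^5)=\ell^4(\nabla_{\bar x}\Psi+o(1))$.

\smallskip\noindent\emph{The dilation.} For $X=x$ the first term is $-2\pi\mathsf q\mathcal R(0)+O(\ell^5)$. For the second we use the kernel
$$|x|+|x'|-|x-x'|=\frac1{2\pi}\int_{\R^3}\Big(\frac1{|x''-x|}-\frac1{|x''|}\Big)\Big(\frac1{|x''-x'|}-\frac1{|x''|}\Big)dx''.$$
It lies between $0$ and $2\sqrt{|x||x'|}$. Moreover $\int|\hat g-Q^5||y-P|^{-3/2}\to0$, $P\to e_1$ and $Q(e_1)=0$. So its integral against $g(x)g(x')$ is $8\pi m_0\mu^2+o(\mu^2)$. By \eqref{mom2} the terms $|x|+|x'|$ contribute $O(\ell^5)$. Therefore
$$t\,\partial_t\wJ=-2\pi\mathsf q\mathcal R(0)-\lambda m_0\mu^2+o(\ell^4)=\ell^4(t\,\partial_t\Psi+o(1)).$$

\smallskip\noindent\emph{The pole.} Moving $P$ with velocity $R^Te$ corresponds to $\mu X=2(e\cdot x)x-|x|^2e$. Then $\mu X\mathcal R=(e\cdot x)\mathcal R(0)+O(\ell^2|x|^2)$. Also $(x+x')|x-x'|=x|x|+x'|x'|+O(|x||x'|)$. By \eqref{mom} and \eqref{mom2},
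\begin{equation}\label{dP}
\nabla_P\wJ=-4\pi q_*\nabla V(P)+O(\ell^4),\qquad q_*=\mu^{1/2}\mathcal R(0)=O(\ell^3).
\end{equation}
Multiplying by $\ell_i$ gives $\nabla_p\wJ=\ell^4(\nabla_p\Psi+o(1))$. This proves (ii).

\smallskip\noindent\emph{Proof of (i).} On the image of $B_j$ we have $|x|\lesssim\ell$. There, by \eqref{mom2}, the last two terms of \eqref{dec} add up to $\mathcal R(0)+O(\ell^3)$, with gradient $O(\ell^3/|x|)$. In the variable $y$ this means
$$-\HH\hat g=\frac{q_*}{|y-P|}+\mathsf e_j,\qquad|\mathsf e_j|\lesssim\ell^3,\quad|\nabla\mathsf e_j|\lesssim\ell^2\langle j\rangle^{-2},$$
so \eqref{negl} holds. Formula \eqref{force2} applies equally to $q_*/|y-P|$. We add its contribution to that of \eqref{dP}, with $\dot P=\dot y_0$, and obtain
$$-4\pi q_*\Big(Q(P)+\sum_j\frac{q_j}{|P-y_j|}\Big)^{\textstyle\cdot}+O(\ell^5|\xi_0'|).$$
By \eqref{norms}, $|\dot y_j-\dot y_0|\lessapprox\ell|j|\,\|\xi'\|$. Also $|\nabla Q(P)\cdot\dot y_0|\lesssim\ell|d_0'|+\ell^2|\xi_0'|$. So this expression is $\lessapprox\ell^4\|\xi'\|$, which is negligible for $\rho=\ell^{3/4}$. \qed

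\subsection{The reduced energy: proof of Proposition \ref{red} in cases (II) and (III)}
Recall that $\rho=\ell^{5/4}$ and $\ell^4\lesssim\mu\lesssim\ell^{12/5}$.

\smallskip\noindent\emph{Step 1: the cluster is almost neutral.} The last assertion of Proposition \ref{ladder} gives $\Phi_0(y_0)=O(\ell^{9/4})$. We combine this with \eqref{hj}, \eqref{HH} and $\G(1_{B_0}\hat g)=O(\ell^4)$. It follows that $V(P)=O(\ell^{9/4})$, and that in $B_0$
\begin{equation}\label{B0}
|\hat w|\lesssim\ell^{9/4}+|y-P|,\qquad|\hat g|=|\widehat{N(w)}|\lesssim\ell^6\,\frac{\ell^{9/2}+|y-P|^2}{|y-P|^3}.
\end{equation}
Both functions vanish for $|y-P|\le c\mu$. By \eqref{HH} and \eqref{H}, on $B_j$ with $j\ne0$,
$$|\HH\hat g|\lesssim\mu\ell^{5/4},\qquad|\nabla\HH\hat g|\lesssim\frac{\mu\ell^{9/4}}{|y-P|^2}+\frac{\mu^2}{|y-P|^3}\lesssim\frac{\ell^{9/5}}{\langle j\rangle^2}.$$
So $\HH\hat g$ satisfies \eqref{negl}.

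Let $B$ be a small fixed ball centered at $\bar x$. We have $\int w^2=\mu^2\int\hat w^2|y-P|^{-4}$. The balls $B_j$ contribute $O(\ell+\ell^{9/2}/\mu)=o(1)$ to the last integral. Outside them $|\hat w|\lesssim\min(|y-P|,\jy^{-1})$ and $\hat w\to Q$. Together with \eqref{B0} and elliptic estimates, this gives
\begin{equation}\label{w2}
\int_Bw^2=(m_0+o(1))\mu^2,\qquad\int_\Omega|x-\bar x|w^2+\|w\|_{C^1(\partial B)}^2\lesssim\mu\ell^{9/2}=o(\mu^2).
\end{equation}

\smallskip\noindent\emph{Step 2: a variation formula.} Vary $\tau$, and move \eqref{mob} with velocity $X$, keeping $(q_j,y_j)$ fixed for $j\ne0$. We have $Y^0=\E(u_\tau)+L_\tau w-g$ and $L_\tau\dot u_\tau\in\Y_0$. Hence $\int Y^0\dot u_\tau=J(u_\tau)^{\textstyle\cdot}-\int g\dot u_\tau$.

For every smooth $u$ the Pohozaev identity reads
$$\int_B\E(u)Xu=\frac\lambda3\int_Bu^2\dv X+\int_{\partial B}(\hbox{a polynomial in $u$ and $\nabla u$}).$$
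Expand the right side at $u_\tau$, and compute its constant and linear parts from the left side. On $B$ we have $\E(u_\tau)=0$ and $L_\tau w=g$, so these parts are $0$ and $\int_BgXu_\tau$. Outside $B$ we have $|g|\lesssim w^2$, and the transplant of $\dot u_\tau+Xu_\tau$ is $(\hat u_\tau)^{\textstyle\cdot}$. So \eqref{var} and \eqref{w2} give
\begin{equation}\label{graft}
\dot\wJ=J(u_\tau)^{\textstyle\cdot}-\int\hat g\,(\hat u_\tau)^{\textstyle\cdot}-\lambda(m_0+o(1))\mu\dot\mu+O\big(\mu\ell^{9/2}\|X\|_{C^2(\Omega)}\big).
\end{equation}

\smallskip\noindent\emph{Step 3: proof of (iii).} For a unit variation of $(\tau,\bar x)$, or of $(\tau',\bar x)$ in case (III), the pair $(q_0,y_0)$ is fixed. Hence $\dot\mu,\dot P=O(\mu)$ and $X$ is bounded. By \eqref{u0}, $|(\hat u_\tau)^{\textstyle\cdot}|\lesssim\ell^2\mu^2|y-P|^{-3}$. With \eqref{B0} we get
$$\int|\hat g\,(\hat u_\tau)^{\textstyle\cdot}|\lesssim\ell^2\mu^2\big(\ell^{-1}+\ell^{21/2}\mu^{-3}\big)\lesssim\ell^{1/2}\mu^2,$$
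and (iii) follows from \eqref{graft}.

\smallskip\noindent\emph{Step 4: proof of (i).} Only the variation of $(q_0,y_0)$ is left. It acts through \eqref{match}. For $|\xi_0'|\le1$ we have $\dot\mu=O(\mu)$ and $\|X\|_{C^2}\lesssim\ell/\mu$. In $B_0$ we have $|(\hat u_\tau)^{\textstyle\cdot}|\lesssim\ell^3|y-P|^{-2}$, so by \eqref{B0} this ball contributes $O(\ell^{11/2})$ to \eqref{graft}. Outside $B_0$,
$$(\hat u_\tau)^{\textstyle\cdot}=\Big(\frac{q_0}{|y-y_0|}\Big)^{\textstyle\cdot}+O\Big(\frac{\ell^3\mu^2}{|y-P|^4}\Big).$$
Therefore
$$\dot\wJ=-4\pi\big(\dot q_0+q_0\dot y_0\cdot\nabla\big)\G(1_{B_0^c}\hat g)(y_0)+O(\ell^{24/5}|\xi_0'|).$$
The error is $O(\ell^{43/10})\|\xi'\|$, which is negligible because $\frac{43}{10}>3+\frac54$. By \eqref{hj}, the main term is the missing term $j=0$ in the sum of Subsection \ref{forces}. This completes the proof of Proposition \ref{red}. \qed

\begin{thebibliography}{99}
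\bibitem{BH} A. Borel, A. Haefliger, \emph{La classe d'homologie fondamentale d'un espace analytique}, Bull. Soc. Math. France 89 (1961).
\bibitem{Br} H. Brezis, \emph{Some of my favorite open problems}, Rend. Lincei Mat. Appl. 34 (2023).
\bibitem{BN} H. Brezis, L. Nirenberg, \emph{Positive solutions of nonlinear elliptic equations involving critical Sobolev exponents}, Comm. Pure Appl. Math. 36 (1983).
\bibitem{CFP} A. Capozzi, D. Fortunato, G. Palmieri, \emph{An existence result for nonlinear elliptic problems involving critical Sobolev exponent}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 2 (1985).
\bibitem{CP} H. Cheikh Ali, B. Premoselli, \emph{Least-energy solutions of the Br\'ezis--Nirenberg problem in the non-coercive case in dimension 3}, arXiv:2509.19145.
\bibitem{Co} C. Conley, \emph{Isolated invariant sets and the Morse index}, CBMS Regional Conf. Ser. Math. 38, AMS, 1978.
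\bibitem{DMPP} M. del Pino, M. Musso, F. Pacard, A. Pistoia, \emph{Large energy entire solutions for the Yamabe equation}, J. Differential Equations 251 (2011).
\bibitem{DS} G. Devillanova, S. Solimini, \emph{Concentration estimates and multiple solutions to elliptic problems at critical growth}, Adv. Differential Equations 7 (2002).
\bibitem{Dr} O. Druet, \emph{Elliptic equations with critical Sobolev exponents in dimension 3}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 19 (2002).
\bibitem{EGPV} P. Esposito, N. Ghoussoub, A. Pistoia, G. Vaira, \emph{Sign-changing solutions for critical equations with Hardy potential}, arXiv:1709.04888.
\bibitem{HLWW} R. He, X. Liu, J. Wei, Y. Wu, \emph{A refined blow-up analysis of the Brezis--Nirenberg equation and its application: the one-bubble case for $N\ge4$}, arXiv:2607.11132.
\bibitem{LS} Y. Li, L. Sun, \emph{Planar doubling nodal solutions to the Yamabe equation with maximal rank}, arXiv:2604.02978.
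\bibitem{Loi} T. L. Loi, \emph{Verdier and strict Thom stratifications in o-minimal structures}, Illinois J. Math. 42 (1998).
\bibitem{MM} A. Malchiodi, M. Montenegro, \emph{Boundary concentration phenomena for a singularly perturbed elliptic problem}, Comm. Pure Appl. Math. 55 (2002).
\bibitem{MW} M. Musso, J. Wei, \emph{Nondegeneracy of nodal solutions to the critical Yamabe problem}, Comm. Math. Phys. 340 (2015).
\bibitem{SWY} L. Sun, J. Wei, W. Yang, \emph{On Brezis' first open problem: a complete solution}, arXiv:2503.06904.
\bibitem{SWY2} L. Sun, J. Wei, W. Yang, \emph{On the 3-D Brezis--Nirenberg problem with small parameter}, 2026.
\bibitem{SWW} A. Szulkin, T. Weth, M. Willem, \emph{Ground state solutions for a semilinear problem with critical exponent}, Differential Integral Equations 22 (2009).
\bibitem{WY} J. Wei, S. Yan, \emph{Infinitely many solutions for the prescribed scalar curvature problem on $\mathbb S^N$}, J. Funct. Anal. 258 (2010).
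\end{thebibliography}

\end{document}
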